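# Gromov's smoothing conjecture for volumic scalar curvature on closed manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that the small balls of a continuous Riemannian metric on a closed manifold satisfy the volume bound corresponding to scalar curvature at least $\kappa$. We prove that the metric is a uniform limit of smooth metrics with scalar curvature at least $\kappa$. This proves Gromov's smoothing conjecture for closed manifolds of every dimension, with no Sobolev or Hölder assumption. In particular, a closed manifold carrying a continuous metric of volumically positive scalar curvature carries a smooth metric of positive scalar curvature.

## 1. Introduction

Let $M$ be a closed connected manifold of dimension $n\ge2$. Let $g$ be a continuous Riemannian metric on $M$, with distance $d$ and volume $\mu$. For $\kappa\in C^0(M)$, write $\mathrm{Sc}^{\rm vol}(g)\ge\kappa$ if, uniformly in $x$,
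$$\mu(B(x,r))\le\omega_nr^n\Big(1-\frac{\kappa(x)}{6(n+2)}r^2+o(r^2)\Big)\qquad(r\to0).\tag{1.1}$$
Write $\mathrm{Sc}^{\rm vol}(g)>\kappa$ if this holds for some continuous function strictly larger than $\kappa$.

Gromov [Gr, §26] defined volumic scalar curvature bounds by comparing all balls below a fixed radius with balls in $\mathbb R^n$ or $S^2\times\mathbb R^{n-2}$; see also [D]. His condition implies (1.1). We paraphrase two of his conjectures.

* **Smoothing.** A continuous metric with $\mathrm{Sc}^{\rm vol}>\kappa$ is a $C^0$ limit of smooth metrics with scalar curvature $R>\kappa$.
* **Topological equivalence.** A manifold with a continuous metric of $\mathrm{Sc}^{\rm vol}>0$ has a smooth metric with $R>0$.

### Previous results

For $C^2$ metrics, (1.1) is classically equivalent to $R\ge\kappa$. Below that regularity, the known results mostly derive volume bounds from curvature assumptions.

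* Deng [D] derives them from curvature-dimension conditions, and proves a stability theorem when the comparison radius is uniform.
* C. Wang and Z. Wang [WW] derive them for $C^1$ metrics from a distributional scalar curvature bound. They show that this implication fails for Hölder metrics.
* Flaim, Hupp and Sturm [FHS] study a Gaussian version of (1.1), and compute it for gluings and cones.

Burkhardt-Guim [BG] characterized the uniform limits of smooth metrics with $R\ge\kappa$ by Ricci flow. Smoothing from a *distributional* bound is known for $W^{1,p}$ metrics with $p>n$ [JSZ], and for $L^\infty\cap W^{1,n}$ metrics [LLS]. For tori, topological equivalence would follow from the generalized Geroch conjecture [Gu], which Chodosh and Vikman proved in dimension two [CV]. To my knowledge, both conjectures above were open for $n\ge3$, even on tori.

### New results

Put
$$k_s(x,y)=(4\pi s)^{-n/2}e^{-d(x,y)^2/4s},\qquad\Theta_s(x)=\int k_s(x,y)\,d\mu(y).$$
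Continuity of $g$ gives $\Theta_s\to1$ uniformly. Integrating (1.1) against $(4\pi s)^{-n/2}\frac r{2s}e^{-r^2/4s}dr$ gives
$$\log\Theta_s\le-\tfrac13\kappa s+o(s)\quad\text{uniformly on }M.\tag{1.2}$$

**Theorem 1.** *Let $g$ be a continuous metric on a closed manifold satisfying (1.1), or just (1.2). Let $g_t$ be its Ricci–DeTurck flow, so that $g_t$ is smooth and $g_t\to g$ uniformly. Then $R(g_t)\ge\kappa-o(1)$ uniformly as $t\to0$. If $\kappa$ is constant, then $R(g_t)\ge\kappa$ for all $t>0$.*

**Corollary 2.** *Both conjectures hold for closed manifolds. If $\mathrm{Sc}^{\rm vol}(g)\ge0$, then either $M$ has a smooth metric with $R>0$, or $(M,d)$ is isometric to a smooth Ricci-flat metric on $M$. If $M$ is a torus, $(M,d)$ is isometric to a flat torus.*

*Proof.* The first statement is immediate. Suppose $R(g_t)\ge0$ vanishes somewhere at a time $t_1$. The strong maximum principle gives $\mathrm{Ric}=0$ on $(0,t_1]$. These $g_t$ are then mutually isometric, and they converge to $(M,d)$ in the Gromov–Hausdorff sense. On a torus, smooth metrics with $R\ge0$ are flat [GL]. ∎

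**Corollary 3.** *Let $n\ge3$ and let $\kappa$ be constant. For a $C^1$ metric $g$ on $M$, the following are equivalent:*

1. *$\mathrm{Sc}^{\rm vol}(g)\ge\kappa$;*
2. *$g$ is a uniform limit of continuous metrics $g_i$ with $\mathrm{Sc}^{\rm vol}(g_i)\ge\kappa$, with no uniformity in $i$ required in (1.1);*
3. *$R(g)\ge\kappa$ distributionally.*

*Proof.* Clearly 1 implies 2. By Theorem 1, condition 2 makes $g$ a uniform limit of smooth metrics with $R\ge\kappa$. For $C^0\cap W^{1,n}$ metrics this is equivalent to 3 [LLS]. Finally, 3 implies 1 by [WW, Theorem 1.3], whose remainder is controlled by the modulus of continuity of $Dg$ and is therefore uniform in the center. ∎

The converse of Theorem 1 fails for continuous metrics [WW, §3]. We do not treat noncompact manifolds, or the version of (1.1) without uniformity in $x$.

### Method

The idea we take from [WW] is to write a volume defect as the pairing of scalar curvature with a weight of one sign, found from an adjoint equation, plus a quadratic remainder. In [WW], $C^1$ regularity makes the remainder negligible. For a continuous metric it can be much larger than the main term. We show instead that, after averaging over centers, it has a favorable sign.

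Our weight solves the conjugate heat equation, and identity (3.5) gives the decomposition. Section 4 handles the remainder at scales much smaller than the ball, and Section 5 handles it at the scale of the ball. We use Perelman's functionals [P] throughout. The heat flow computations are in the spirit of Hein and Naber [HN].

## 2. The flow and the weight

Fix a smooth metric $\bar g$ sufficiently $C^0$-close to $g$. By Simon's theorem ([S1]; see [S2, §3]), the Ricci–DeTurck equation
$$\partial_tg_t=g_t^{ab}\bar\nabla_a\bar\nabla_bg_t+g_t^{-1}*g_t*\overline{\rm Rm}+g_t^{-1}*g_t^{-1}*\bar\nabla g_t*\bar\nabla g_t\tag{2.1}$$
has a smooth solution on an interval $(0,T]$, with $g_t\to g$ uniformly and $|\bar\nabla^kg_t|\le C_kt^{-k/2}$. Apply interpolation to $g_t-\hat g$, with $\hat g$ smooth and arbitrarily close to $g$. This gives
$$|\bar\nabla^{k+1}g_t|=o(t^{-(k+1)/2}),\qquad|\nabla^k{\rm Rm}|=o(t^{-1-k/2})\qquad(k\ge0).\tag{2.2}$$
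Unmarked geometric quantities refer to $g_t$, and $\mu_t$ is its volume measure.

Pulling back by the DeTurck diffeomorphisms gives a Ricci flow. The operator $\Box=\partial_t-g_t^{ab}\bar\nabla_a\bar\nabla_b$ on functions then becomes $\partial_t-\Delta$. We compute tensor identities in that gauge, using evolving orthonormal frames. Write ${\rm Rm}(S)_{ij}=R_{ikjl}S_{kl}$, with ${\rm Rm}(g_t)={\rm Ric}$. The standard identities are
$$\begin{gathered}\Box\nabla\xi=\nabla\Box\xi,\qquad\Box\nabla^2\xi=\nabla^2\Box\xi+2{\rm Rm}(\nabla^2\xi),\\ \Box{\rm Ric}=2{\rm Rm}({\rm Ric}),\qquad\Box{\rm Rm}={\rm Rm}*{\rm Rm}.\end{gathered}\tag{2.3}$$

Fix a smooth positive probability measure $\nu_T$. Let $\nu_t=e^{-\phi}\mu_t$ be its conjugate heat flow, characterized by
$$\frac d{dt}\int\xi\,d\nu_t=\int\Box\xi\,d\nu_t.\tag{2.4}$$
For a fixed smooth $\xi$ the function $\Box\xi$ is bounded. Hence $\nu_t$ converges weakly to a probability measure $\nu_0$. Let $\|\cdot\|$ be the $L^2(\nu_t)$ norm, and put
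$$E={\rm Ric}+\nabla^2\phi,\qquad w=2\Delta\phi-|\nabla\phi|^2+R,$$
$$\mathcal F_t=\int(R+|\nabla\phi|^2)\,d\nu_t=\int w\,d\nu_t,\qquad A=\|E\|^2,\qquad Q=\|{\rm Rm}\|^2.$$
Perelman's identities [P] read
$$\Box\phi=-w,\qquad(\partial_t+\Delta-2\nabla\phi\cdot\nabla)w=2|E|^2,\qquad\mathcal F'=2A.\tag{2.5}$$
Constants may depend on the flow and on $\nu_T$. Hypothesis (1.2) is not used until Section 7.

**Lemma 2.1.** *We have $|\nabla\phi|=o(t^{-1/2})$ and $|\nabla^2\phi|+|\partial_t\phi|=o(t^{-1})$.*

*Proof.* Bochner's formula gives
$$(-\partial_t-\Delta+2\nabla\phi\cdot\nabla)|\nabla\phi|^2\le4|{\rm Ric}||\nabla\phi|^2+2|\nabla R||\nabla\phi|.$$
By (2.2), $y=\sqrt t\max|\nabla\phi|$ satisfies $-ty'\le(-\frac12+o(1))y+o(1)$ almost everywhere. So $y\to0$ as $t\to0$.

Now rescale parabolically about $(x,t)$ so that $t$ becomes $1$. On a fixed cylinder about $(x,1)$, both $\nabla\phi$ and $\partial_t\phi+\Delta\phi$ are $o(1)$. Testing against a spatial bump function shows that $\phi-\phi(x,1)=o(1)$ there. Interior Schauder estimates for the linear equation satisfied by $e^{\phi(x,1)-\phi}$ give the remaining bounds. ∎

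**Lemma 2.2.** *For every $\epsilon>0$,*
$$|Q-4A|(t)\le C_\epsilon+\epsilon\int_t^T(Q+A)(t')\,\frac{dt'}{t'}.$$
*In particular, $A\in L^1(0,T)$ implies $Q\in L^1(0,T)$.*

*Proof.* Write $\simeq$ for equality up to $o(t^{-1})(Q+A)$. Since ${\rm Rm}$, $E$ and $w$ are $o(t^{-1})$, all cubic terms below have this size. Let ${\rm div}_\phi=e^\phi{\rm div}\,e^{-\phi}$. The contracted Bianchi identities give
$${\rm div}_\phi E=\tfrac12\nabla w,\qquad({\rm div}_\phi{\rm Rm})_{ijk}=\pm(\nabla_iE_{jk}-\nabla_jE_{ik}).$$
Square the second Bianchi identity, and also the last formula, and integrate by parts. This gives
$$\|\nabla{\rm Rm}\|^2\simeq2\|{\rm div}_\phi{\rm Rm}\|^2\simeq4\|\nabla E\|^2-\|\nabla w\|^2.$$
By (2.3) and (2.5), $\Box E=2{\rm Rm}(E)-\nabla^2w$. So (2.4) gives
$$Q'\simeq-2\|\nabla{\rm Rm}\|^2,\qquad A'\simeq-2\|\nabla E\|^2+\|\nabla w\|^2,\qquad(\|w\|^2)'\simeq2\|\nabla w\|^2.$$
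Thus $(Q-4A)'\simeq-2\|\nabla w\|^2$. The identity for $\|w\|^2$ bounds $2\int_t^T\|\nabla w\|^2$ by $\|w\|^2(T)$ plus the integrated error. Integration proves the inequality.

For the last assertion, take $\epsilon=\frac12$, integrate over $[t_1,T]$, absorb the $Q$ term, and let $t_1\to0$. ∎

**Lemma 2.3.** *For every small $\epsilon>0$ there are smooth functions $\mathfrak m,\Xi\ge0$ on some $M\times(0,t_\epsilon]$ such that*
$$\mathfrak m\le\epsilon,\qquad\Box\mathfrak m\le-\Xi+C_\epsilon,\qquad|\nabla\mathfrak m|^2\le C\epsilon\,\Xi,\qquad t|{\rm Rm}|^2\le C\,\Xi,$$
*where $C$ is independent of $\epsilon$.*

*Proof.* Put $h=g_t-\hat g$, with $\hat g$ smooth and close enough to $g$. Take norms with respect to $\bar g$. For small $t$, equation (2.1), its derivative and Young's inequality give
$$\Box|h|^2\le-|\bar\nabla h|^2+C_\epsilon,\qquad\Box|\bar\nabla h|^2\le-|\bar\nabla^2h|^2+C|\bar\nabla h|^4+C_\epsilon.$$
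Since $t|\bar\nabla h|^2\to0$, we can take $\mathfrak m=3|h|^2+t|\bar\nabla h|^2$ and $\Xi=1+|\bar\nabla h|^2+t|\bar\nabla^2h|^2$. ∎

## 3. The weighted identity

For each small $s>0$ choose $t_0=t_0(s)\in(0,s^2]$ so small that
$$\|g_{t_0}-g\|_\infty\le s^2,\qquad\Big|\int\partial_s\log\Theta_s\,d(\nu_{t_0}-\nu_0)\Big|\le s.\tag{3.1}$$
Put $\tau=t-t_0$ and $\sigma=s+\tau$. In Sections 3–6, $o(\cdot)$ refers to $s\to0$ and is uniform in the space and time variables.

For $x\in M$, let $F_x=e^{-\psi_x}$ solve
$$\Box F_x=0,\qquad F_x(y)|_{\tau=0}=k_s(x,y)/\Theta_s(y).$$
The initial data are positive and Lipschitz. They are attained uniformly and in $H^1$, with bounded gradients. At all times $\int F_x\,d\mu(x)=1$.

For a family of tensors $S_x$, put $\langle S\rangle=\int S_xF_x\,d\mu(x)$. Differentiating $\langle1\rangle=1$ gives
$$\langle\nabla\psi\rangle=0,\qquad\langle\nabla^2\psi\rangle=\langle d\psi\otimes d\psi\rangle.\tag{3.2}$$
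Define
$$B_x=\nabla^2\psi_x-\frac{g_t}{2\sigma},\qquad j=2\sigma\langle|B|^2\rangle,\qquad b=\int j\,d\nu_t.$$
With $\mathcal L=\Box+2\nabla_{\nabla\psi_x}$ we have $\Box(F_xS_x)=F_x\mathcal LS_x$. Since $\Box\psi=-|\nabla\psi|^2$, (2.3) gives
$$\begin{gathered}\mathcal L\psi=|\nabla\psi|^2,\qquad\mathcal L\nabla\psi=0,\\ \mathcal LB=-2B^2-\tfrac2\sigma B+2{\rm Rm}\big(B+\tfrac{g_t}{2\sigma}-d\psi\otimes d\psi\big).\end{gathered}\tag{3.3}$$

**Lemma 3.1.** *For $0<\tau\le s$, the function $\hat F=s^{n/2}F_x$ satisfies*
$$\hat F\,(1+s^2|\nabla\psi|^4)\le Ce^{-c\,d(x,\cdot)^2/s},\qquad\hat F-s^{n/2}k_\sigma(x,\cdot)=o(1),$$
$$|\nabla\hat F|\le Cs^{-1/2},\qquad|\nabla^2\hat F|\le C(s\tau)^{-1/2}.$$

*Proof.* Initially $|\nabla\psi|\le C(d/s+s^{-1/2})$. By (3.3), $\hat F(1+s^2|\nabla\psi|^4)$ is a subsolution. Let $D$ be the squared distance from $x$ in a fixed smooth embedding of $M$ in Euclidean space. Then $D\asymp d^2$, $|\bar\nabla D|^2\le CD$ and $|\bar\nabla^2D|\le C$. So $\exp(C\tau/s-cD/\sigma)$ is a supersolution for small $c$ and large $C$. This proves the first bound, and hence the third.

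In a chart centered at $x$ with $g(x)=\delta$, cut off $s^{n/2}$ times the Euclidean heat kernel at time $\sigma$. By continuity of $g_t$ up to $t=0$, this function solves the equation up to an error $o(1/s)$. It has the right initial data up to $o(1)$. The maximum principle gives the second bound.

Finally, $\tau|\nabla^2\hat F|^2+|\nabla\hat F|^2$ is a subsolution, because $\tau|{\rm Rm}|=o(1)$. Starting this argument at a positive time and letting that time tend to zero gives the last bound. ∎

For a probability measure $\rho=e^{-q}\mu_t$, Perelman's entropy is
$$\mathcal W(\rho,\sigma)=\int\big(\sigma(|\nabla q|^2+R)+q\big)\,d\rho-\tfrac n2\log(4\pi\sigma)-n.$$
The function $p(x)=\int F_x\,d\nu_t$ is independent of time. Put $\Pi=p\mu$ and $\rho_x=F_x\nu_t/p(x)$; these are probability measures. Define
$$\overline{\mathcal W}(\tau)=\int\mathcal W(\rho_x,\sigma)\,d\Pi(x),$$
$$\Psi(\tau)=\int\big(\sigma\langle|\nabla\psi|^2\rangle+\langle\psi\rangle+\phi\big)\,d\nu_t+\int p\log p\,d\mu-\tfrac n2\log(4\pi\sigma)-n.$$
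By (3.2), $\overline{\mathcal W}=\Psi+\sigma\mathcal F$. By (2.4), (3.2) and (3.3),
$$\Psi'=\int\big\langle2|\nabla\psi|^2-2\sigma|\nabla^2\psi|^2\big\rangle\,d\nu_t-\mathcal F-\frac n{2\sigma}=-b-\mathcal F.\tag{3.4}$$
In particular, $b$ is integrable at $\tau=0$. Integrating and using $\mathcal F'=2A$, we get for every $v\in(0,s]$
$$\Psi(0)+s\mathcal F_T=\overline{\mathcal W}(v)+\int_0^vb\,d\tau-2\int_0^v\tau A\,d\tau+2s\int_v^{T-t_0}A\,d\tau.\tag{3.5}$$

Section 7 bounds $\Psi(0)$ from above by ball volumes. The right side of (3.5) is the quadratic remainder, and our main estimate determines its sign.

**Proposition 3.2.** *For every continuous metric $g$, we have $\Psi(0)+s\mathcal F_T\ge-o(s)$.*

To measure errors, put
$$\Omega(\tau)=\min(\tau,s^{3/2}\tau^{-1/2}),\qquad\Lambda=s+\int_0^{T-t_0}\Omega\,(Q+A)\,d\tau.$$
We have $\int_0^\tau\Omega\le2\tau\Omega(\tau)$ and $\int_0^T\Omega=O(s^{3/2})$. So Lemma 2.2 and Fubini's theorem give
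$$\int_0^{T-t_0}\Omega\,|Q-4A|\,d\tau=o(\Lambda).\tag{3.6}$$

## 4. The gain at small scales

**Proposition 4.1.** *There is $\theta\in(0,\frac18]$ with the following property. Put $u=\theta s$ and $\gamma(\tau)=\min(\tau,u,4u-\tau)_+$. For all small $s$,*
$$\tfrac35\int\gamma Q\,d\tau\le\int_0^ub\,d\tau+\tfrac1{10}\int_0^{4u}b\,d\tau.$$

What matters is that $\frac35>\frac12$, since $Q$ is close to $4A$ and the negative term in (3.5) is $2\int\tau A$.

*Proof.* Put $G=2\sigma\langle d\psi\otimes d\psi\rangle$, $H=G-g_t$ and $\beta=|H|^4$. We work on $0<\tau\le s$, where Lemma 3.1 gives $\langle|\nabla\psi|^4\rangle\le Cs^{-2}$.

**Step 1: a differential inequality.** Let $\delta=1/100$. Put $\chi=\chi_0(\hat F)$, where $0\le\chi_0\le1$ is smooth, vanishes on $[0,\eta]$ and equals $1$ on $[2\eta,\infty)$. By Lemma 3.1 we can fix $\eta>0$, independently of $s$, so that
$$G^\chi:=2\sigma\langle\chi^2d\psi\otimes d\psi\rangle\ge G-\delta g_t.$$
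On the support of $\chi$, the same lemma gives
$$|\nabla\psi|^2+|\nabla\chi|^2+|\mathcal L\chi^2|\le C/s,\qquad|B|\le C(s\tau)^{-1/2}.$$
Therefore (3.3) and Young's inequality give
$$\mathcal L(2\sigma\chi^2|B|^2)\le-(2-\delta)2\sigma\chi^2|\nabla B|^2+\delta|{\rm Rm}|^2+C\big((s\tau)^{-1/2}+|{\rm Rm}|\big)2\sigma|B|^2.$$

If $S_{ijk}$ is symmetric in $j,k$, then $\sum(S_{ijk}-S_{jik})^2\le3|S|^2$. This follows by expanding $\sum(S_{ijk}+S_{jki}+S_{kij})^2\ge0$. Since $\nabla_iB_{jk}-\nabla_jB_{ik}=\pm R_{ijkl}\nabla_l\psi$, we obtain
$$2\sigma\langle\chi^2|\nabla B|^2\rangle\ge\tfrac13R_{ijkl}R_{ijkm}G^\chi_{lm}.$$
Where $|H|\le\delta$, we have $G^\chi\ge(1-2\delta)g_t$. Elsewhere $\beta\ge\delta^4$. Moreover $\frac13(2-\delta)(1-2\delta)-\delta>\frac35$. Hence $\tilde b=\int2\sigma\langle\chi^2|B|^2\rangle\,d\nu_t\le b$ satisfies
$$\tilde b'\le-\tfrac35Q+C\int\beta|{\rm Rm}|^2\,d\nu_t+\Big(\frac C{\sqrt{s\tau}}+\frac{o(1)}\tau\Big)b.$$

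Multiply by $\gamma$ and integrate. There is no boundary term at $0$, since integrability of $b$ gives $\liminf_{\tau\to0}\tau\tilde b=0$. As $\gamma'\le1_{[0,u]}$, we get
$$\tfrac35\int\gamma Q\le\int_0^ub+\big(C\sqrt\theta+o(1)\big)\int_0^{4u}b+C\int_0^{4u}\!\!\int\tau\beta|{\rm Rm}|^2\,d\nu_t\,d\tau.\tag{4.1}$$
Here $C$ is independent of $\theta$. Fix $\theta\le\frac18$ with $C\sqrt\theta\le\frac1{20}$.

**Step 2: the last term of (4.1) is $o(1)\int_0^{4u}b$.** The argument follows the Bellman function proof of Carleson's embedding theorem. By (3.2), $H=2\sigma\langle B\rangle$, so $|H|^2\le Csj$. Also $|H|\le C$. We have
$$\nabla_kG_{il}=2\sigma\langle\psi_{ki}\psi_l+\psi_i\psi_{kl}-\psi_i\psi_k\psi_l\rangle,\qquad\Box G=G/\sigma-4\sigma\langle(\nabla^2\psi)^2\rangle.$$
Cauchy–Schwarz and the fourth moment bound give $|\nabla H|^2+|\Box H|\le C(j+1/s)$. Since $|H|^2(j+1/s)\le Cj$, it follows that
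$$\beta\le Csj,\qquad|\Box\beta|\le Cj,\qquad|\nabla\beta|^2\le C\beta j.\tag{4.2}$$
The first two bounds control the mean and the total variation of $\int\beta\,d\nu_t$ on $[0,4u]$. Thus
$$\sup_{0<\tau\le4u}\int\beta\,d\nu_t\le C_\theta\int_0^{4u}b.$$
By Lemma 2.3, (4.2) and Young's inequality,
$$\Box(\mathfrak m\beta)\le-\tfrac12\beta\,\Xi+(C\epsilon+C_\epsilon s)j.$$
Integrate using (2.4). Since $\mathfrak m\le\epsilon$ and $\tau|{\rm Rm}|^2\le C\Xi$, we find
$$\int_0^{4u}\!\!\int\tau\beta|{\rm Rm}|^2\,d\nu_t\,d\tau\le(C_\theta\epsilon+C_\epsilon s)\int_0^{4u}b.$$
As $\epsilon$ is arbitrary, the proposition follows. ∎

## 5. A logarithmic Sobolev estimate

**Proposition 5.1.** *Fix $\vartheta\in(0,1]$ and put $v=\vartheta s$. Then*
$$\overline{\mathcal W}(v)\ge-\tfrac12\int_v^{s+2v}(s+2v-\tau)\,Q\,d\tau-o(\Lambda).$$

We need three lemmas. For a vector field $V$, let $\delta^*V$ be half the Lie derivative of the metric along $V$.

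**Lemma 5.2.** *Let $\mathsf g_r$ be a Ricci flow on $M$, let $\lambda=1-r>0$, and let $V$ be a smooth time-dependent vector field. Let $\rho_r$ be the law of the diffusion with generator $\Delta-2V$, started from a smooth positive density. Then*
$$\frac d{dr}\mathcal W(\rho_r,\lambda)\le2\lambda\int\Big|{\rm Ric}+\delta^*V-\frac{\mathsf g}{2\lambda}\Big|^2d\rho_r.$$

*Proof.* Let $e^{-q}$ be the density of $\rho_r$, and put $P={\rm Ric}+\nabla^2q-\mathsf g/2\lambda$. The measure moves with velocity $-\nabla q+2U$, where $U=\nabla q-V$.

The velocity $-\nabla q$ is that of the conjugate heat flow. Together with the changes of $\mathsf g$ and $\lambda$, it contributes $2\lambda\int|P|^2d\rho$, by [P, §3].

By diffeomorphism invariance, transport by $2U$ has the same effect as varying the metric by $4\delta^*U$ with $\rho$ fixed. The first variation of $\mathcal W$ at fixed $\rho$ is $-\lambda\int P\cdot\dot{\mathsf g}\,d\rho$. So the total derivative is
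$$2\lambda\int\big(|P|^2-2P\cdot\delta^*U\big)\,d\rho\le2\lambda\int|P-\delta^*U|^2d\rho.\qquad∎$$

**Lemma 5.3.** *If $|{\rm Rm}|\le1$ and the injectivity radius is bounded below, then $\mathcal W(\rho,\lambda)\ge-C\sqrt\lambda$ for all $\rho$ and all small $\lambda$.*

*Proof.* Choose a partition $\sum\chi_i^2=1$ subordinate to balls of radius $\lambda^{1/4}$, with $\sum|\nabla\chi_i|^2\le C\lambda^{-1/2}$. Write $\chi_i^2\rho=m_i\rho_i$ with $\rho_i$ a probability measure. The localization formula for the Dirichlet energy and concavity of entropy give
$$\mathcal W(\rho,\lambda)\ge\sum m_i\mathcal W(\rho_i,\lambda)-C\sqrt\lambda.$$
On each ball the metric is Euclidean up to a factor $1+O(\sqrt\lambda)$. The Euclidean logarithmic Sobolev inequality $\mathcal W\ge0$, used at scale $(1-C\sqrt\lambda)\lambda$, gives $\mathcal W(\rho_i,\lambda)\ge-C\sqrt\lambda$. ∎

On $\mathbb R^n$, let $\|\cdot\|_\lambda$ be the $L^2$ norm for the density $(4\pi\lambda)^{-n/2}e^{-|y|^2/4\lambda}$. Let ${\rm Ric}'$ and ${\rm Rm}'$ be the linearizations at the flat metric, and put
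$$S_\lambda(h)={\rm Ric}'(h)+\frac1{4\lambda}\,y\cdot\partial h.$$

**Lemma 5.4.** *Let $h$ be a smooth symmetric 2-tensor on $\mathbb R^n$ whose derivatives of order at most two grow at most exponentially. Then*
$$\inf_{Z\in C_c^\infty}\|S_\lambda(h)+\delta^*Z\|_\lambda^2\le\tfrac14\|{\rm Rm}'(h)\|_\lambda^2.$$

*Proof.* By scaling, take $\lambda=\frac12$. The adjoint of $\partial_i$ is $\partial_i^*=y_i-\partial_i$, and $[\partial_j,\partial_i^*]=\delta_{ij}$. The operator $N=\partial_i^*\partial_i=-\Delta+y\cdot\partial$ equals $m$ on Hermite polynomials of degree $m$. Since ${\rm Ric}'(h)\equiv-\frac12\Delta h$ modulo the image of $\delta^*$, we have $S_\lambda(h)\equiv\frac12Nh$.

Both $S_\lambda$ and ${\rm Rm}'$ are bounded from Gaussian $H^2$ to $L^2$, and polynomial vector fields can be cut off. By density and orthogonality, we may assume that $h$ has pure Hermite degree $m$. Subtracting its orthogonal projection onto the image of $\delta^*$, we may also assume $\partial_i^*h_{ij}=0$. This changes neither side of the inequality.

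If a vector field $\xi$ has degree $m$ and $\partial_i^*\xi_i=0$, the commutation relation gives
$$\sum_{i,j}\|\partial_i\xi_j-\partial_j\xi_i\|^2=2(m+1)\|\xi\|^2.$$
So $C_{ijk}=\partial_ih_{jk}-\partial_jh_{ik}$ has $\|C\|^2=2(m+1)\|h\|^2$. It has degree $m-1$, and $\partial_k^*C_{ijk}=h_{ij}-h_{ji}=0$. Apply the formula again to $2{\rm Rm}'_{ijkl}=\pm(\partial_kC_{ijl}-\partial_lC_{ijk})$. We get
$$\|{\rm Rm}'(h)\|^2=m(m+1)\|h\|^2\ge\|Nh\|^2.\qquad∎$$

The case $m=2$ is related to Cheng's expansion of $\mathcal W$ for a fixed smooth metric [C]. We need all degrees, because the curvature varies at the scale of the Gaussian.

*Proof of Proposition 5.1.*

**Step 1: rescaling.** Put $\sigma=s+v$, $r=(\tau-v)/\sigma$ and $\lambda=1-r$. Divide the metrics by $\sigma$ and pass to the Ricci flow $\mathsf g_r$, using diffeomorphisms equal to the identity at $r=0$.

For $-\vartheta/4\le r\le1$, the curvature and all its derivatives are $o(1)$, and so are $\nabla\phi$ and $\partial_r\phi$. The metrics $\mathsf g_r$ and $g/\sigma$ agree up to a factor $1+o(1)$. In particular, balls of radius $\varrho$ have volume at most $C\varrho^n$, and at least $\varrho^n/C$ if $\varrho\le s^{-1/2}$.

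Let $\mathsf d$ be the distance of $\mathsf g_0$, and put $\Gamma_\lambda=(4\pi\lambda)^{-n/2}e^{-\mathsf d^2/4\lambda}$. Lemmas 2.1 and 3.1 give, at $r=0$:

* $\Pi=(1+o(1))\nu$ as measures;
* the density of $\rho_x$ is at most $Ce^{-c\,\mathsf d(x,\cdot)^2}$, and equals $\Gamma_1(x,\cdot)+o(1)$.

Define $\alpha=\alpha(x)>0$ by
$$\alpha^2=s^{3/2}+\int_{-\vartheta/4}^1\int|{\rm Rm}|^2e^{-\mathsf d(x,\cdot)}\,d{\rm vol}\,dr.$$
Then $\alpha=o(1)$. We claim that, uniformly in $x$,
$$\mathcal W(\rho_x,1)\ge-\tfrac12\int_0^1\lambda\int|{\rm Rm}|^2\,\Gamma_\lambda(x,\cdot)\,d{\rm vol}\,dr-o(\alpha^2).\tag{5.1}$$

The claim implies the proposition. Indeed, $|\phi(x,0)-\phi(y,r)|\le o(1)(1+\mathsf d(x,y))$. Hence $\int\alpha^2d\Pi\le C\Lambda$, and
$$\Big(\int\Gamma_\lambda(x,\cdot)\,d\Pi(x)\Big)\,d{\rm vol}\le(1+o(1))\,d\nu$$
at each time $r\in[0,1)$, uniformly in $r$. It remains only to integrate (5.1) against $\Pi$ and undo the scaling.

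**Step 2: coordinates.** Regard $\Box{\rm Rm}={\rm Rm}*{\rm Rm}$ as a linear system whose coefficients have bounded derivatives. Interior estimates give
$$|\nabla^k{\rm Rm}|\le C_k\alpha\,e^{\mathsf d(x,\cdot)/2}\qquad(0\le r\le1).$$
Put $L=(\log1/\alpha)^{2/3}$. Then $L\ll s^{-1/2}$. For all fixed $C,c>0$ we have $\alpha e^{CL}\to0$ and $e^{-cL^2}=O(\alpha^3)$.

By [CGT], a ball of radius $\varrho$ with $|{\rm Rm}|\le\varrho^{-2}$ and volume at least $\varrho^n/C$ has injectivity radius at least $c\varrho$ at its center. Taking $\varrho$ to be a large multiple of $L$, we get normal coordinates for $\mathsf g_0$ on $B(x,3L)$. Write $\mathsf g_r=\delta+\alpha h$ in these coordinates. The Jacobi equation and its derivatives at $r=0$, followed by integration of the flow, give
$$|\partial_y^kh|+|\partial_y^k\partial_rh|\le C_ke^{|y|}\qquad(|y|\le2L,\ 0\le r\le1).\tag{5.2}$$

Suppose (5.1) fails, by a margin $\eta\alpha^2$ with $\eta>0$ fixed, along a sequence $(s,x)$ with $s\to0$. Along a subsequence, $h\to h_\infty$ locally uniformly with all spatial derivatives. There is a vector field $Z\in C_c^\infty(\mathbb R^n\times[0,1))$ such that
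$$\int_0^12\lambda\|S_\lambda(h_\infty)+\delta^*Z\|_\lambda^2\,dr\le\tfrac12\int_0^1\lambda\|{\rm Rm}'(h_\infty)\|_\lambda^2\,dr+\frac\eta2.\tag{5.3}$$
To construct it, apply Lemma 5.4 at each time, and patch by a partition of unity in $r$ using convexity. Near $r=1$ take $Z=0$. This is possible because $\lambda\|S_\lambda(h_\infty)\|_\lambda^2$ is bounded.

**Step 3: the diffusion.** Let $\zeta$ be a cutoff equal to $1$ on the unit ball and supported in the ball of radius $2$. Apply Lemma 5.2, starting from $\rho_x$, with
$$V=\zeta(y/L)\,\frac y{2\lambda}+\alpha Z.$$
Put $S={\rm Ric}+\delta^*V-\mathsf g/2\lambda$. Stop at $\lambda=\alpha^6$ and use Lemma 5.3 there. This gives
$$\mathcal W(\rho_x,1)\ge-C\alpha^3-\int_0^{1-\alpha^6}2\lambda\int|S|^2d\rho_r\,dr.\tag{5.4}$$
Everywhere $|S|\le C/\lambda$. On $|y|\le L$ we have $S={\rm Ric}+\alpha(y\cdot\partial h/4\lambda+\delta^*Z)$. So on this ball
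$$\lambda|S|^2\le C\alpha^2(1+|y|^2/\lambda)e^{2|y|},\tag{5.5}$$
and $S/\alpha\to S_\lambda(h_\infty)+\delta^*Z$ locally uniformly for $\lambda>0$.

Until it leaves $\{|y|<L\}$, the diffusion satisfies
$$dY=-\frac Y\lambda\,dr+dX,\qquad dX=\mathbf b\,dr+\sqrt2\,\mathbf a\,dW,\qquad X_0=0.$$
Here $W$ is a Brownian motion, and $\mathbf b$ and $\mathbf a-I$ are uniformly $o(1)$. After exit, continue $Y$ in $\mathbb R^n$ with $\mathbf b=0$ and $\mathbf a=I$. A start outside the ball counts as an exit, and in that case set $Y_0=0$. Then
$$Y_r=\lambda Y_0+\lambda\int_0^r\frac{dX_{r'}}{1-r'}.$$
Hence $Y_r/\sqrt\lambda$ is uniformly sub-Gaussian, and $Y_r$ converges in law to $N(0,2\lambda I)$.

Integration by parts gives $\sup|Y|\le|Y_0|+2\sup|X|$. So the exit probability is at most $Ce^{-cL^2}$, and exiting paths contribute at most $Ce^{-cL^2}\log(1/\alpha)=o(\alpha^2)$ to (5.4).

For the other paths, use (5.5) and dominated convergence. The upper limit of the integral in (5.4), divided by $\alpha^2$, is then at most the left side of (5.3). By Fatou's lemma, the lower limit of the integral in (5.1), divided by $\alpha^2$, is at least $\int_0^1\lambda\|{\rm Rm}'(h_\infty)\|_\lambda^2dr$. This contradicts the margin $\eta\alpha^2$. ∎

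## 6. Proof of Proposition 3.2

Let $\mathcal R=\Psi(0)+s\mathcal F_T$, and take $u$ and $\gamma$ from Proposition 4.1. For $v\in\{u,4u\}$, combine (3.5), Proposition 5.1 and (3.6). This gives
$$\mathcal R\ge\int_0^vb\,d\tau+2\int c_vA\,d\tau-o(\Lambda),\qquad c_v(\tau)=\begin{cases}-\tau,&\tau\le v,\\ \min(\tau-2v,s),&\tau\ge v.\end{cases}$$
Add the inequality for $u$ to one tenth of the inequality for $4u$. By Proposition 4.1 and (3.6),
$$\tfrac{11}{10}\mathcal R\ge2\int\big(\tfrac65\gamma+c_u+\tfrac1{10}c_{4u}\big)A\,d\tau-o(\Lambda).$$
Since $8u\le s$, the coefficient in parentheses has the following lower bounds.

| Range of $\tau$ | Lower bound |
|---|---|
| $[0,u]$ | $\frac1{10}\tau$ |
| $[u,3u]$ | $\frac9{10}\tau-\frac45u$ |
| $[3u,s]$ | $\frac9{10}\tau-2u$ |
| $\tau\ge s$ | $\frac34s$ |

Each is at least $\frac1{10}\min(\tau,s)\ge\frac1{10}\Omega$. By (3.6), $5\int\Omega A\ge\Lambda-s-o(\Lambda)$. Therefore
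$$\mathcal R\ge c(\Lambda-s)-o(\Lambda)=(c-o(1))(\Lambda-s)-o(s)\ge-o(s).\qquad∎$$

## 7. Proof of Theorem 1

Assume (1.2), and put $\bar\kappa=\int\kappa\,d\nu_0$.

**Step 1: a lower bound for $\mathcal F$.** Write $\nu_{t_0}=f_s\Theta_s\mu$, so that $p(x)=\int k_s(x,y)f_s(y)\,d\mu(y)$. By symmetry of $k_s$,
$$\begin{aligned}J_s&:=\int\log f_s\,d\nu_{t_0}-\int p\log\frac p{\Theta_s}\,d\mu\\&=\int\Big[\inf_{c>0}\int\Big(f_s\log\frac{f_s}c-f_s+c\Big)k_s(x,\cdot)\,d\mu\Big]d\mu(x)\ \ge0.\end{aligned}\tag{7.1}$$

At $\tau=0$ we have $\psi_x=d^2/4s+\frac n2\log(4\pi s)+\log\Theta_s$, and
$$\nabla\psi=\nabla(d^2/4s)-\langle\nabla(d^2/4s)\rangle.$$
Since $|\nabla d|_g\le1$ almost everywhere,
$$s\langle|\nabla\psi|_g^2\rangle\le\langle d^2/4s\rangle=s\,\partial_s\log\Theta_s+\tfrac n2.$$
Put $\ell(s)=\int\log\Theta_s\,d\nu_0$. By (3.1), (1.2) and the weak convergence $\Pi\to\nu_0$,
$$\Psi(0)\le2s\ell'(s)+\int\log\Theta_s\,d\Pi-J_s+o(s)\le2s\ell'(s)-\tfrac13\bar\kappa s-J_s+o(s).$$

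Now $\ell(0+)=0$ and $\ell(s)\le-\bar\kappa s/3+o(s)$. So $\ell'(s_i)\le-\bar\kappa/3+o(1)$ along a sequence $s_i\to0$. Proposition 3.2 applies with $T$ replaced by any fixed $t\in(0,T]$. It gives
$$\mathcal F_t\ge\bar\kappa+\liminf_{s\to0}J_s/s\qquad(0<t\le T).\tag{7.2}$$

In particular, $A$ is integrable, and so is $Q$ by Lemma 2.2. Since $\frac d{dt}\int R\,d\nu_t=2\|{\rm Ric}\|^2$, both $\int R\,d\nu_t$ and $\|\nabla\phi\|^2$ have finite limits as $t\to0$. Call the second limit $I_0$. It remains to prove that $\liminf J_s/s\ge I_0$.

The functions $z_t=e^{-\phi/2}$ are bounded in $H^1$, and $z_t^2\mu_t\to\nu_0$. So $z_t\to z$ in $L^2$ and weakly in $H^1$, where $\nu_0=z^2\mu$.

**Step 2: $I_0\le4\int|\nabla z|_g^2\,d\mu$.** Let $t<t_1$, and evolve a function $\xi$ by $\Box\xi=0$ from time $t$. By (2.3),
$$\Box\Delta\xi=2\,{\rm Ric}\cdot\nabla^2\xi,\qquad2\int_t^{t_1}\|\nabla^2\xi\|^2\le\|\nabla\xi\|^2(t).$$
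Also $\int|\xi|\,d\nu$ is nonincreasing, and
$$\int\Delta\xi\,d\nu=\int\nabla\xi\cdot\nabla\phi\,d\nu=\int\xi\,(|\nabla\phi|^2-\Delta\phi)\,d\nu.$$
Compare this quantity at the times $t$ and $t_1$. For every $\xi\in H^1$ we obtain
$$\Big|\int z_t\nabla\xi\cdot\nabla z_t\,d\mu_t\Big|\le C(t_1)\int|\xi|\,d\nu_t+C\Big(\int_0^{t_1}Q\,dt'\Big)^{1/2}\|\nabla\xi\|_{L^2(\nu_t)}.\tag{7.3}$$
The coefficient of the last norm tends to zero with $t_1$.

Let $[\,\cdot\,]$ denote truncation to $[1/K,K]$. First take $\xi=\log(z_t/[z_t])$. Its gradient is bounded in $L^2(\nu_t)$. By Sobolev's inequality, $\int|\xi|\,d\nu_t\to0$ uniformly in $t$ as $K\to\infty$. So (7.3) gives
$$\lim_{K\to\infty}\limsup_{t\to0}\int_{\{z_t\notin[1/K,K]\}}|\nabla z_t|^2d\mu_t=0.\tag{7.4}$$

Next fix $K'>K$ and take $\xi=(\log[z_t]-\log[z])\min(1,K'/z_t)$. Its gradient is bounded in $L^2(\nu_t)$, and $\int|\xi|\,d\nu_t\to0$. So the left side of (7.3) tends to zero. Its integrand is
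$$|\nabla[z_t]|^2-\min(z_t,K')\nabla\log[z]\cdot\nabla z_t+O(\log K)\,1_{\{z_t>K'\}}|\nabla z_t|^2.$$
Moreover $\min(z_t,K')\nabla\log[z]\to\nabla[z]$ in $L^2$. Let $t\to0$, and then let $K'\to\infty$ using (7.4). We get
$$\limsup_{t\to0}\int|\nabla[z_t]|^2d\mu_t\le\int|\nabla[z]|_g^2\,d\mu.$$
Letting $K\to\infty$ and using (7.4) again completes the step.

**Step 3: $\liminf J_s/s\ge4\int|\nabla z|_g^2\,d\mu$.** Given $\delta>0$, choose a smooth metric $\hat g$ with $(1+\delta)g\le\hat g\le(1+2\delta)g$. Let $\hat\mu$ be its volume and $\hat P_s$ its heat semigroup. For small $s$, the kernel of $\hat P_s$ is at most $(1+\delta)k_s$. This follows from the short-time expansion near the diagonal and Varadhan's formula away from it.

The integrand in (7.1) is nonnegative, so we may compare kernels, as in the Holley–Stroock argument:
$$\begin{aligned}J_s&\ge(1-C\delta)\int\big(f_s\log f_s-\hat P_sf_s\log\hat P_sf_s\big)\,d\hat\mu\\&=(1-C\delta)\int_0^s4\int\Big|\nabla\sqrt{\hat P_af_s}\Big|^2_{\hat g}\,d\hat\mu\,da.\end{aligned}$$
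As $s\to0$, $f_s\to z^2$ in $L^1$. Hence $\hat P_af_s\to z^2$ in $L^1$, uniformly for $a\le s$. Use lower semicontinuity of the Dirichlet energy, and then let $\delta\to0$.

**Conclusion.** By (7.2) and Steps 2 and 3,
$$\int R(g_T)\,d\nu_T\ge\lim_{t\to0}\int R\,d\nu_t=\mathcal F_{0+}-I_0\ge\int\kappa\,d\nu_0.$$
For smooth $\kappa'\le\kappa$, (2.4) gives
$$\int\kappa\,d\nu_0\ge\int\kappa'\,d\nu_T-CT\|\bar\nabla^2\kappa'\|_\infty,$$
with $C$ independent of $\nu_T$ and $T$. The measure $\nu_T$ was arbitrary, and $T$ may be replaced by any smaller positive time. Therefore
$$R(g_t)\ge\kappa'-Ct\,\|\bar\nabla^2\kappa'\|_\infty\quad\text{on }M\times(0,T].$$
If $\kappa$ is constant, take $\kappa'=\kappa$. In general, approximate $\kappa$ uniformly from below. ∎
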